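# Thurston's Theorem for Homeomorphism Groups of Stratified Spaces

Claude

*Autonomous unpublished manuscript*

## Abstract

A theorem of Thurston says that the homeomorphism group of a closed manifold, made discrete, has the same homology as the classifying space of the topological group. We prove that the same holds in the presence of arbitrary conical singularities. For every compact CS set $X$ in the sense of Siebenmann, and so for every finite polyhedron, the map $B\mathrm{Homeo}(X)^\delta\to B\mathrm{Homeo}(X)$ has acyclic homotopy fibre. The result extends to groups preserving closed unions of strata, and to noncompact spaces such as singular quasi-projective varieties. The proof uses no foliations. We show that the group of infinitesimal homeomorphisms of $X$ is acyclic, which also gives a local and quantitative form of the theorem.

## 1. Introduction

A topological group $G$ has an underlying discrete group $G^\delta$, and hence there is a map $BG^\delta\to BG$. The target classifies bundles with structure group $G$, and the source classifies flat ones. For Lie groups this map is usually far from being an isomorphism on integral homology, although it is conjectured to be one with finite coefficients [Mi]. Homeomorphism groups behave better. In 1971 Mather proved that the discrete group of compactly supported homeomorphisms of $\mathbb R^n$ is acyclic [Ma]. In 1974 Thurston deduced, by means of foliation theory, that $BG^\delta\to BG$ is a homology isomorphism when $G$ is the homeomorphism group of a closed manifold [T]. McDuff [Mc], building on Segal [Se], gave a proof which also covers interiors of compact manifolds. Nariman [N] found a proof without foliations in dimensions at most three.

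The topological theory of homeomorphism groups has long been available for singular spaces. In 1972 Siebenmann [Si] extended the deformation theorems of Černavskii and Edwards–Kirby [EK] to locally cone-like stratified spaces, or *CS sets*. These include polyhedra, algebraic varieties and the underlying spaces of smooth orbifolds. It is natural to ask whether Thurston's theorem extends with them. Outside manifolds, there are acyclicity results for special spaces, such as the Menger compacta [ST], but we know of no general result for polyhedra. Two difficulties arise. The classical proof rests on a single local model, $\mathbb R^n$, whereas a stratified space has many models, which degenerate to one another. Moreover, Mather's argument displaces the support of a homeomorphism from itself, and this cannot be done at an isolated singular point.

In this paper we answer the question affirmatively, for all compact CS sets and in all degrees.

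### 1.1 Overview of the approach

The homeomorphisms supported in an open set do not form a normal subgroup, which makes local results hard to glue. This difficulty disappears for *infinitesimal* homeomorphisms, that is, germs of families converging to the identity. Support conditions then define normal subgroups, and the Hochschild–Serre spectral sequence gives a Mayer–Vietoris principle in the lowest nonvanishing degree.

We apply this principle to covers by cones which are themselves infinitesimal, yet much larger than the displacement of the homeomorphisms in a given cycle. *Every* homeomorphism supported in such a cone is infinitesimal, so the cycle can be killed by constructions which are not small at the scale of the cone. For these we use the arguments of Mather and Segal. Finally, we pass from the infinitesimal group to $BG$ by the method of universal cycles that Suslin introduced for matrix groups [Su].

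### 1.2 Organization and main results

Section 2 recalls Siebenmann's theorem and derives the fragmentation and covering lemmas that we need.

Section 3 treats the local models.

**Theorem 1.1.** *Let $(V_\alpha)$ be any family of conical open subsets of a CS set. Then the discrete group $\prod_\alpha \mathrm{Homeo}_c(V_\alpha)$ is acyclic.*

The gluing argument occupies Section 4.

**Theorem 1.2.** *Let $X$ be a compact CS set and $(S,s_0)$ a pointed metric space. Consider the maps $S\to\mathrm{Homeo}(X)$ which send $s_0$ to the identity and are continuous at $s_0$. The group of germs at $s_0$ of such maps is acyclic.*

In Section 5 we deduce that small cycles bound small chains. Write $\|g\|=\sup_x d(gx,x)$, and let $|z|$ be the sum of the absolute values of the coefficients of a chain $z$.

**Theorem 1.3.** *Let $X$ be a compact CS set and $m\ge1$. There is a constant $K$ with the following property. For every $\varepsilon>0$ there is $\delta>0$ such that every integral $m$-cycle $z$ in the bar complex of $\mathrm{Homeo}(X)$, all of whose entries have norm less than $\delta$, bounds a chain $w$ with entries of norm less than $\varepsilon$ and with $|w|\le K|z|$.*

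This leads to our main result.

**Theorem 1.4.** *Let $X$ be a compact CS set. Let $Z_1,\dots,Z_r$, with $r\ge0$, be closed subsets, each a union of connected components of strata. Let $G$ be the group of homeomorphisms of $X$ that preserve every $Z_l$. Then the homotopy fibre of*
$$BG^\delta\longrightarrow BG$$
*is acyclic. In particular, this map is an isomorphism on homology with every local coefficient system on $BG$.*

Section 6 contains examples and consequences, including the case of noncompact varieties.

### 1.3 Conventions and notation

- Homology of a group means homology of the discrete group, with integer coefficients unless stated otherwise. *Acyclic* means having the integral homology of a point.
- $\mathrm{Homeo}(X)$ has the compact-open topology. For compact $X$ we fix a metric $d$, and give $\mathrm{Homeo}(X)$ the right-invariant metric $\|gh^{-1}\|$.
- A homeomorphism is *supported in* a set if it is the identity outside that set. $\mathrm{Homeo}_c(V)$ is the group of homeomorphisms of $V$ supported in compact subsets.

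## 2. Preliminaries on stratified sets

### 2.1 CS sets

A *filtered space* is a metrizable space $X$ with closed subsets
$$\emptyset=X^{(-1)}\subset X^{(0)}\subset\dots\subset X^{(n)}=X.$$
Its *$k$-stratum* is $X^{(k)}\setminus X^{(k-1)}$. For a compact filtered space $L$, let $cL$ be the open cone on $L$, with apex $v$. The cone on the empty set is a point. We filter $\mathbb R^k\times cL$ by placing $\mathbb R^k\times c(L^{(j-1)})$ in degree $k+j$, for $j\ge0$.

**Definition 2.1.** An open subset of a filtered space is **conical** if it is isomorphic, as a filtered space, to some $\mathbb R^k\times cL$. A **CS set** is a filtered space in which every point corresponds to $(0,v)$ in some conical neighbourhood.

The $k$-stratum of a CS set is a $k$-manifold. Conical open sets form a basis, so CS sets are locally compact and locally connected.

### 2.2 Deformation and fragmentation

**Theorem 2.2** (Siebenmann [Si, §§0–2]). *Let $X$ be a CS set, $U\subset X$ open and $K\subset U$ compact. There are a compact set $C\subset U$ and a neighbourhood of the inclusion in the space of open embeddings $e:U\to X$, with the compact-open topology, on which there is a deformation $e\mapsto e_t$, $0\le t\le1$, through open embeddings, such that:*

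1. *$e_t$ depends continuously on $(e,t)$, and $e_0=e$;*
2. *$e_1$ is the inclusion on $K$, and $e_t=e$ outside $C$;*
3. *if $e$ is the inclusion, so is every $e_t$.*

For the rest of this section $X$ is a compact CS set and $G=\mathrm{Homeo}(X)$. Taking $K=U=X$ shows that $G$ is locally contractible: every ball about the identity contains a smaller ball which contracts inside it.

**Lemma 2.3.** *Given $K\subset U\subset X$ as above and $\eta>0$, there is $\theta>0$ with the following property. Every open embedding $e:U\to X$ which moves points by at most $\theta$ agrees on $K$ with some $u\in G$ satisfying $\|u\|\le\eta$.*

*Proof.* Let $C$ be as in Theorem 2.2, and let $C'\subset U$ be a compact neighbourhood of $C$.

Any open embedding $e'$ close enough to the inclusion has image containing $C'$. To see this, choose an open set $V\supset C'$ with compact closure in $U$. Cover $C'$ by finitely many connected open sets $W$ with $\overline W\subset V$. If $e'$ is close to the inclusion, then each $W$ meets $e'(V)$ and misses $e'(\overline V\setminus V)$. Hence $W\cap e'(V)$ is nonempty, open and closed in $W$, and so equals $W$.

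For small $\theta$, both $e$ and $e_1$ are close to the inclusion. Then $e(C)$ and $e_1(C)$ lie in $C'\subset e(U)\cap e_1(U)$. Since $e=e_1$ outside $C$, it follows that $e(U)=e_1(U)$. The map $e\circ e_1^{-1}$ is thus a homeomorphism of this open set, supported in $e_1(C)$. Let $u$ be its extension by the identity. It agrees with $e$ on $K$, and $\|u\|\le\sup_{x\in C}d(ex,e_1x)\le\eta$ if $\theta$ is small. ∎

**Lemma 2.4.** *For every $\eta>0$ there is $\theta(\eta)>0$ with the following property. Let $A,B\subset X$ be arbitrary subsets. Suppose that $\|g\|\le\theta(\eta)$, and that $g$ fixes every point whose distances from $A$ and from $B$ are both less than $\eta$. Then there is $u\in G$ with*
$$\|u\|\le\eta,\qquad u|_A=g|_A,\qquad u|_B=\mathrm{id}.$$

*Proof.* Fix a finite cover of $X$ by closed sets of diameter less than $\eta/4$. Let $A'$ and $B'$ be the unions of the members meeting $A$ and $B$ respectively. Let $V_A$ and $V_B$ be their open $\eta/4$-neighbourhoods.

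Suppose that $\|g\|\le\eta/4$. Define $e$ on $V_A\cup V_B$ to be $g$ on $V_A$ and the identity on $V_B$. The two definitions agree on the overlap, and $e$ is an open map. It is also injective: if $a\in V_A$ and $ga\in V_B$, then $a$ is at distance less than $\eta$ from both $A$ and $B$, so $ga=a$.

Apply Lemma 2.3 with $K=A'\cup B'$ and $U=V_A\cup V_B$. Only finitely many pairs $(K,U)$ occur, so one value of $\theta$ serves for all of them. ∎

### 2.3 Covers with a bounded number of colours

**Lemma 2.5.** *Let $K$ be a compact subset of a CS set $Y$, equipped with a metric. There is an integer $b$ such that, for every $\eta>0$, the set $K$ is covered by finitely many conical open sets of diameter less than $\eta$ which fall into $b$ families, each consisting of pairwise disjoint sets.*

*Proof.* Fix an upper bound for the dimensions of the strata. We use descending induction on the least dimension $k$ of a nonempty stratum, the case $Y=\emptyset$ being trivial.

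The set $K$ is a finite union of compact subsets of conical open sets, and the numbers $b$ add. Using the inductive hypothesis for those conical sets that miss the $k$-stratum, we may therefore assume that $Y=\mathbb R^k\times cL$.

The complement of the axis $\mathbb R^k\times v$ is $Y'\cong\mathbb R^{k+1}\times L$. It covers the compact CS set $\overline Y=T^{k+1}\times L$, whose strata have dimension greater than $k$. Let $b'$ be the number supplied for $\overline Y$ by the inductive hypothesis.

Given $\eta$, cover the part of $K$ on the axis by products of small open cubes with a small cone neighbourhood of $v$. The cubes can be chosen to fall into $2^k$ disjoint families. What remains of $K$ is a compact subset $K'$ of $Y'$.

Cover $\overline Y$ by $b'$ disjoint families of conical sets. If these sets are small enough, they are evenly covered, only finitely many of their lifts meet $K'$, and those lifts have diameter less than $\eta$. Lifts of a disjoint family are disjoint. Hence $b=2^k+b'$ works. ∎

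**Remark 2.6.** For a finite simplicial complex, one can use the open stars of the vertices in the barycentric subdivision of a fine triangulation, coloured by the dimension of the corresponding simplex.

## 3. Homeomorphisms of Cones

In this section we prove Theorem 1.1. Call a conical open set $V$ **pinned** if it has the form $cL$ and every element of $\mathrm{Homeo}_c(V)$ fixes the apex. A product of two acyclic groups is acyclic, so we may treat the pinned and unpinned sets separately.

### 3.1 Cones whose apex can be moved

We use the following form of Mather's argument.

**Theorem 3.1** ([Ma], [V], [B]). *Let $\Gamma$ be a group. Suppose that for every finitely generated subgroup $H$ there are a homomorphism $\psi:H\to\Gamma$, with image commuting with $H$, and an element $\sigma\in\Gamma$ such that $\sigma^{-1}\psi(h)\sigma=h\psi(h)$ for all $h\in H$. Then $\Gamma$ is acyclic.*

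**Proposition 3.2.** *If none of the $V_\alpha$ is pinned, then $\prod_\alpha\mathrm{Homeo}_c(V_\alpha)$ is acyclic.*

*Proof.* Let $V$ be unpinned and $K\subset V$ compact. We claim that there is $\sigma\in\mathrm{Homeo}_c(V)$ such that the sets $\sigma^j(K)$, $j\ge0$, are pairwise disjoint and converge to a point outside their union.

First let $V=\mathbb R^k\times cL$ with $k\ge1$. Then $V$ is an open cone about each point of its axis. A compactly supported homeomorphism, radial about $(e_1,v)$, carries $K$ into an arbitrarily small neighbourhood of that point. Another one, radial about $(0,v)$, acts as scaling by $1/4$ on a large bounded set. A conjugate of the second by the first is the required $\sigma$.

Now let $V=cL$, and suppose that $g\in\mathrm{Homeo}_c(V)$ moves $v$. The point $gv$ lies in a stratum of positive dimension, so it has a conical neighbourhood $W\subset V$ of the first kind. A radial compression followed by $g$ carries $K$ into $W$. Conjugating the element obtained for $W$ proves the claim.

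If $H$ is a finitely generated subgroup of the product, its $\alpha$-components are supported in a compact set $K_\alpha\subset V_\alpha$. Choose $\sigma_\alpha$ for $K_\alpha$, and put
$$\psi(h)_\alpha=\prod_{j\ge1}\sigma_\alpha^{j}h_\alpha\sigma_\alpha^{-j}.$$
This is a compactly supported homeomorphism, because the supports of the factors are disjoint and converge to a point. Theorem 3.1 applies. ∎

### 3.2 Half-open cylinders

Suppose that $V=cL$ is pinned. Remove the apex and reverse the radial coordinate. This identifies $\mathrm{Homeo}_c(V)$ with the group of homeomorphisms of $L\times[0,\infty)$ that are the identity near $L\times0$. The following statement therefore completes the proof of Theorem 1.1.

**Theorem 3.3.** *Let $(L_\alpha)$ be a family of compact metrizable spaces. Let $\Gamma_\alpha$ be the group of homeomorphisms of $L_\alpha\times[0,\infty)$ that are the identity near $L_\alpha\times0$. Then $\Gamma=\prod_\alpha\Gamma_\alpha$ is acyclic.*

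For a single compact manifold $L$ this goes back to Segal [Se]. We follow his idea of cutting the cylinder along sequences of slices and pushing homology to infinity.

We may assume that every $L_\alpha$ is nonempty. For an interval $J$, write $L[J]$ for $L\times J$. A homeomorphism is *radial* if it has the form $\mathrm{id}_L\times\lambda$.

**Definition 3.4.** For $g\in\Gamma_\alpha$ and $r>0$, the **wall** $(g,r)$ is the germ along $L_\alpha\times0$ of the map $(x,s)\mapsto g(x,r+s)$.

The *open region* of the wall is $g(L_\alpha[0,r))$, and its *closed region* is $g(L_\alpha[0,r])$. These depend only on the wall, since the open region is the union of those path components of the complement of $g(L_\alpha\times r)$ that meet $L_\alpha\times0$. We write $w<w'$ if the closed region of $w$ lies in the open region of $w'$.

A **fence** consists of a sequence of walls $w_{\alpha,0}<w_{\alpha,1}<\cdots$ for each $\alpha$, whose regions exhaust $L_\alpha\times[0,\infty)$. The *standard fence* has $w_{\alpha,n}=(\mathrm{id},n+1)$.

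**Lemma 3.5.** *The group $\Gamma$ acts transitively on fences.*

*Proof.* We work with one $\alpha$ and drop it from the notation.

Suppose that $0<r<r'$ and $L[0,r]\subset g(L[0,r'))$. We claim that some $h\in\Gamma$ is the identity near $L[0,r]$ and equals $g$ near $L[r',\infty)$. Choose $r<s<s'<r'$ with $L[0,s']\subset g(L[0,r'))$. Choose a radial $\lambda$, compactly supported in $L(0,s')$, which carries $L[0,s]$ into the set where $g$ is the identity. Then $h=\lambda^{-1}g\lambda$ has the required properties.

Now take a fence. After precomposing with radial homeomorphisms, we may write its $n$-th wall as $(g_n,n+1)$. For $n\ge1$, apply the claim to $g_{n-1}^{-1}g_n$, with $r=n$ and $r'=n+1$, to obtain $h_n$. Define a map to be $g_0$ on $L[0,1]$ and $g_{n-1}h_n$ on $L[n,n+1]$. It equals $g_n$ near $L\times\{n+1\}$, and it maps $L[n,n+1]$ homeomorphically onto the set between the corresponding walls. Hence it is an element of $\Gamma$ which carries the standard fence to the given one. ∎

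Let $W_q$ be the set of tuples $(w^0,\dots,w^q)$ of fences which are *interleaved*, meaning that for each $\alpha$
$$w^0_{\alpha,0}<w^1_{\alpha,0}<\dots<w^q_{\alpha,0}<w^0_{\alpha,1}<w^1_{\alpha,1}<\cdots.$$
Omitting a fence defines face maps, so $W_\bullet$ is a semi-simplicial $\Gamma$-set. Let $Q=|W_\bullet|\times_\Gamma E\Gamma$.

**Lemma 3.6.** *The space $Q$ is acyclic.*

*Proof.* It suffices to prove this with coefficients in an arbitrary field $\mathbb F$. Put
$$P=\prod_\alpha\prod_{n\ge0}\mathrm{Homeo}_c\big(L_\alpha\times(0,1)\big).$$
We refer to the factors as *blocks*. Placing two elements side by side in each block gives a homomorphism $*:P\times P\to P$. Define endomorphisms $\sigma$ and $F$ of $P$ by
$$(\sigma p)_{\alpha,0}=1,\qquad (\sigma p)_{\alpha,n+1}=p_{\alpha,n},\qquad (Fp)_{\alpha,n}=p_{\alpha,0}*p_{\alpha,1}*\dots*p_{\alpha,n}.$$

We will use the following observation repeatedly. Suppose that two homomorphisms into $P$ place, in each block, the same finite list of homeomorphisms in the same order on disjoint subintervals. On any finitely generated subgroup they are then conjugate, by an element of $P$ that is radial in each block. Hence they induce the same map on homology.

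It follows that $*$ makes $H=H_*(P;\mathbb F)$ an associative unital algebra. With the diagonal coproduct, $H$ is a connected graded cocommutative Hopf algebra, and $\sigma$ is a Hopf algebra endomorphism. Write $S$ for the antipode and $\star$ for convolution. The same observation gives, on $H$,
$$F=(\sigma F)\star\mathrm{id},\qquad F\sigma=\sigma F. \tag{3.1}$$

An element of $W_q$ is a single fence, with its walls numbered modulo $q+1$. By Lemma 3.5, $\Gamma$ acts transitively on $W_q$. The stabilizer of the standard element is $P^{q+1}$, where the $j$-th factor acts on the blocks immediately preceding the walls of $w^j$. Omitting a fence merges adjacent blocks. Up to the rearrangements just described, the face maps are therefore
$$d_j(p^0,\dots,p^q)=(p^0,\dots,p^j*p^{j+1},\dots,p^q)\quad(j<q),$$
$$d_q(p^0,\dots,p^q)=(\sigma p^q*p^0,\;p^1,\dots,p^{q-1}).$$

Thus the $E^1$-page of the skeletal spectral sequence of $Q$ is the Hochschild complex of $H$, with coefficients in the bimodule $H$ whose left action is twisted by $\sigma$. By the standard description of the Hochschild homology of a Hopf algebra (compare [CE, X.6]),
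$$E^2=\mathrm{Tor}^H(M,\mathbb F).$$
Here $M$ is $H$ with the right action $x\cdot h=\sum\pm\,\sigma(Sh')\,x\,h''$.

Consider the map of right modules
$$\Lambda:H\to M,\qquad \Lambda(h)=1\cdot h,\qquad\text{that is,}\quad \Lambda=(\sigma S)\star\mathrm{id}.$$
It is also a map of coalgebras, by cocommutativity. Since $\sigma SF$ is the convolution inverse of $\sigma F$, (3.1) gives
$$\Lambda F=(\sigma SF)\star F=\mathrm{id}.$$
So $\Lambda$ is surjective. If $x$ is primitive, then $\Lambda x=x-\sigma x$, and (3.1) gives
$$F\Lambda x=Fx-\sigma Fx=x.$$
A map of connected graded coalgebras which is injective on primitives is injective. Hence $M$ is free of rank one, and $E^2=\mathbb F$ is concentrated in bidegree $(0,0)$. ∎

*Proof of Theorem 3.3.* Every homology class of $B\Gamma$ is carried by a map from a finite simplicial complex $K$. By Lemma 3.6, it suffices to lift this map to $Q$.

Let $\widetilde K\to K$ be the associated principal $\Gamma$-covering. Number the vertices of $K$ as $0,\dots,k-1$, and choose a lift $\tilde u$ of each vertex $u$. For adjacent vertices, define $g_{uv}\in\Gamma$ by requiring that the lifted edge at $\tilde u$ end at $g_{uv}\tilde v$, and put $g_{uu}=1$. Then $g_{uv}g_{vw}=g_{uw}$ on each simplex.

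For each $\alpha$, choose radii $0<r_0<r_1<\cdots$ tending to infinity, such that
$$g_{uv}\big(L_\alpha[0,r_n]\big)\subset L_\alpha[0,r_{n+1})$$
for all $n$ and all of the finitely many $g_{uv}$. Let $w^u$ be the fence whose $n$-th wall is $(\mathrm{id},r_{kn+u})$. For each simplex $u_0<\dots<u_q$, the displayed inclusions and the cocycle identity show that the fences $g_{u_0u_j}w^{u_j}$, $0\le j\le q$, are interleaved.

Hence $g\tilde u\mapsto gw^u$ defines a $\Gamma$-equivariant semi-simplicial map $\widetilde K\to W_\bullet$. Passing to homotopy orbits gives the required lift. ∎

## 4. Infinitesimal Homeomorphisms: Gluing the Local Models

Throughout this section, $X$ is a compact CS set with more than one point, and $G=\mathrm{Homeo}(X)$. We will prove Theorem 1.2 by induction on the homological degree. To carry out the induction we need a class of groups that is closed both under restricting supports and under passing to a finer scale.

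### 4.1 Scales and supports

Let $b$ be the number given by Lemma 2.5 for $K=X$. We choose numbers $1=\varepsilon_0>\varepsilon_1>\cdots$ inductively.

Given $\varepsilon_k$, choose a finite cover of $X$ by conical open sets of diameter less than $\varepsilon_k$, divided into disjoint families $\mathcal U_k^1,\dots,\mathcal U_k^b$. Put
$$\chi^a_k(x)=\max_{V\in\mathcal U_k^a}d(x,X\setminus V),$$
with value $0$ if the family is empty. These functions are $1$-Lipschitz, and $\max_a\chi_k^a$ is everywhere positive. Now choose $\varepsilon_{k+1}>0$ such that
$$\varepsilon_{k+1}\le\varepsilon_k/4,\qquad \varepsilon_{k+1}\le\theta(\varepsilon_k),\qquad \varepsilon_{k+1}\le\min_X\,\max_a\chi^a_k, \tag{4.1}$$
where $\theta$ is the function of Lemma 2.4.

Fix a set $I$ and a function $t:I\to\mathbb N$. We say that a statement holds *eventually* if it holds for all $i$ with $t(i)$ sufficiently large. Limits over $I$ are understood in the same sense. Let $G^*$ be the quotient of $G^I$ by the subgroup of families that are eventually trivial.

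**Definition 4.1.** Let $\kappa:I\to\mathbb N$ be a function, and let $f=(f_i)_{i\in I}$ be a family of $1$-Lipschitz functions $X\to[0,\infty)$. Then $\mathcal N(\kappa,f)$ is the set of $g\in G^*$ such that:

- (a) for every $c\in\mathbb N$, eventually $\|g_i\|\le\varepsilon_{\kappa(i)+c}$;
- (b) for some $c\in\mathbb N$, eventually $g_i$ is supported in $\{f_i\ge\varepsilon_{\kappa(i)+c}\}$.

Informally, $g$ is infinitesimal compared with the scale $\kappa$, and is supported where $f$ is appreciable at that scale. Clearly $\mathcal N(\kappa,f)$ is a subgroup of $G^*$.

Condition (a) is equivalent to the existence of a function $\omega:I\to\mathbb N$, tending to infinity, such that eventually $\|g_i\|\le\varepsilon_{\kappa(i)+\omega(i)}$. Indeed, one can take for $\omega(i)$ the largest $c\le t(i)$ for which the inequality in (a) holds at $i$.

From now on we usually omit the index $i$, and inequalities are meant to hold eventually.

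**Lemma 4.2.** *The group $\mathcal N(\kappa,f)$ is normal in $\mathcal N(\kappa,1)$, and*
$$\mathcal N(\kappa,f)\cap\mathcal N(\kappa,f')=\mathcal N(\kappa,\min(f,f')),$$
$$\mathcal N(\kappa,f)\cdot\mathcal N(\kappa,f')=\mathcal N(\kappa,\max(f,f')).$$

*Proof.* Conjugation by an element of $\mathcal N(\kappa,1)$ moves supports by at most $\varepsilon_{\kappa+c+1}$. Since $f$ is $1$-Lipschitz, it carries a support in $\{f\ge\varepsilon_{\kappa+c}\}$ into $\{f\ge\varepsilon_{\kappa+c+1}\}$. This proves normality. The formula for the intersection is immediate, as is the inclusion $\subset$ in the formula for the product.

For the other inclusion, let $g$ satisfy (a) and be supported in $\{\max(f,f')\ge\varepsilon\}$, where $\varepsilon=\varepsilon_{\kappa+c}$. Choose $\omega\to\infty$ with $\|g\|\le\varepsilon_{\kappa+\omega+1}$. Put
$$\eta=\varepsilon_{\kappa+\omega},\qquad A=\{f'\le\varepsilon/4\},\qquad B=\{f\le\varepsilon/4\}.$$
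Eventually $\eta\le\varepsilon/4$, so $g$ fixes every point at distance less than $\eta$ from both $A$ and $B$. Also $\|g\|\le\theta(\eta)$, by (4.1).

Lemma 2.4 gives $u$ with $\|u\|\le\eta$, equal to $g$ on $A$ and to the identity on $B$. Then $u\in\mathcal N(\kappa,f)$ and $u^{-1}g\in\mathcal N(\kappa,f')$. ∎

### 4.2 Acyclicity

**Lemma 4.3.** *Let $N=N_1N_2$, where $N_1$ and $N_2$ are normal subgroups. Let $m\ge1$, and suppose that $H_j(N_1)=H_j(N_1\cap N_2)=0$ for $0<j<m$. Then*
$$H_m(N_1)\oplus H_m(N_2)\longrightarrow H_m(N)$$
*is surjective.*

*Proof.* Put $R=N/N_1=N_2/(N_1\cap N_2)$. The Hochschild–Serre spectral sequence of the first extension shows that $H_m(N_1)\to H_m(N)\to H_m(R)$ is exact. That of the second shows that $H_m(N_2)\to H_m(R)$ is surjective. ∎

**Theorem 4.4.** *Every group $\mathcal N(\kappa,f)$ is acyclic.*

*Proof.* Let $m\ge1$. Assume that $H_j$ vanishes for $0<j<m$ on all of these groups. Let $z$ be an $m$-cycle of $\mathcal N(\kappa,f)$.

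*Step 1: passing to a finer scale.* The cycle involves finitely many group elements. Choose $c$ and $\omega\to\infty$ such that each of them has norm at most $\varepsilon_{\kappa+2\omega}$ and is supported in $\{f\ge\varepsilon_{\kappa+c}\}$. Put
$$\lambda=\kappa+\omega,\qquad f'=\max\big(0,\;f-\varepsilon_{\kappa+c}/2\big).$$
These elements have norm at most $\varepsilon_{\lambda+\omega}$, and they are supported in $\{f'\ge\varepsilon_\lambda\}$. So $z$ is a cycle of the subgroup $\mathcal N(\lambda,f')\subset\mathcal N(\kappa,f)$.

*Step 2: reducing to one colour.* For $1\le a\le b$, put $h^a=\min(f',\chi^a_\lambda)$. By (4.1) we have $\max_a\chi^a_\lambda\ge\varepsilon_{\lambda+1}$, and hence
$$\mathcal N(\lambda,f')=\mathcal N\big(\lambda,\max_a h^a\big).$$
Apply Lemmas 4.2 and 4.3 repeatedly. All the subgroups and intersections which occur are covered by the inductive hypothesis. We conclude that $H_m(\mathcal N(\lambda,f'))$ is generated by the images of the groups $H_m(\mathcal N(\lambda,h^a))$.

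It now suffices to show that each inclusion $\mathcal N(\lambda,h^a)\subset\mathcal N(\kappa,f)$ factors through an acyclic group.

*Step 3: killing one colour.* Fix $a$. Let $\mathcal V_i$ be the set of members of $\mathcal U^a_{\lambda(i)}$ which meet $\{f'_i>0\}$. Let $D$ be the image in $G^*$ of
$$\prod_{i\in I}\ \prod_{V\in\mathcal V_i}\mathrm{Homeo}_c(V).$$
The group $D$ is the colimit, as $t_0\to\infty$, of the same products taken over $\{i:t(i)\ge t_0\}$. It is therefore acyclic, by Theorem 1.1.

Let $g\in\mathcal N(\lambda,h^a)$. For some $c'$, it is supported in the compact set $\{h^a\ge\varepsilon_{\lambda+c'}\}$, which lies in the disjoint union of the members of $\mathcal V$. A point of this set lying in $V$ is at distance at least $\varepsilon_{\lambda+c'}$ from $X\setminus V$, and eventually $\|g\|<\varepsilon_{\lambda+c'}$. So $g$ and $g^{-1}$ map each $V$ into itself. Hence $g\in D$.

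Finally, the members of $\mathcal V$ have diameter less than $\varepsilon_\lambda=\varepsilon_{\kappa+\omega}$. Therefore every element of $D$ satisfies (a) for the scale $\kappa$. On each member of $\mathcal V$ we have
$$f\ge\varepsilon_{\kappa+c}/2-\varepsilon_\lambda\ge\varepsilon_{\kappa+c+1},$$
which gives (b). Thus
$$\mathcal N(\lambda,h^a)\subset D\subset\mathcal N(\kappa,f),$$
and $z$ is a boundary. ∎

*Proof of Theorem 1.2.* The case where $X$ has at most one point is trivial. Otherwise take $I=S\setminus\{s_0\}$ and $t(s)=\lfloor1/d(s,s_0)\rfloor$. The group of germs is $\mathcal N(0,1)$. ∎

## 5. From Infinitesimal to Global

We now deduce Theorems 1.3 and 1.4. The first two subsections adapt Suslin's argument [Su]. In them, $X$ is a compact CS set and $G=\mathrm{Homeo}(X)$.

### 5.1 Small cycles

*Proof of Theorem 1.3.* Let $\mathcal N_k$ be the group of Theorem 1.2 for $S=G^k$, based at $(1,\dots,1)$. Write $C_*$ for the unnormalized bar complex. The coordinate projections $G^k\to G$ define a tautological simplex $\gamma_k\in C_k(\mathcal N_k)$.

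The face maps $d_j:G^k\to G^{k-1}$ of the bar construction are continuous and preserve base points. They therefore induce homomorphisms $d_j^*:\mathcal N_{k-1}\to\mathcal N_k$. Put $\Delta=\sum_j(-1)^jd_j^*$, acting on chains. Then
$$\Delta\Delta=0,\qquad \partial\Delta=\Delta\partial,\qquad \partial\gamma_k=\Delta\gamma_{k-1}.$$

We construct chains $s_k\in C_{k+1}(\mathcal N_k)$, starting from $s_0=0$, such that
$$\partial s_k=\gamma_k-\Delta s_{k-1}\qquad(k\ge1). \tag{5.1}$$
For $k=1$ the right side is a cycle, as is every $1$-chain. For $k\ge2$ its boundary is
$$\Delta(\gamma_{k-1}-\partial s_{k-1})=\Delta\Delta s_{k-2}=0.$$
Since $\mathcal N_k$ is acyclic, $s_k$ exists.

Choose representatives for the finitely many germs occurring in $s_m$ and $s_{m-1}$. Evaluation at points of $G^m$ and $G^{m-1}$ defines linear operators on bar chains whose entries are near the identity. By (5.1), these satisfy
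$$\partial s_m(z)=z-s_{m-1}(\partial z)$$
whenever the entries of $z$ are sufficiently small.

If $z$ is a cycle, take $w=s_m(z)$ and $K=|s_m|$. The entries of $w$ are small when those of $z$ are, because each germ is continuous at the base point and sends it to the identity. ∎

### 5.2 The homotopy fibre

For any topological group $G$, the homotopy fibre of $BG^\delta\to BG$ is the simplicial set
$$\overline BG=\mathrm{Sing}(G)/G^\delta,$$
where $G^\delta$ acts by right translation. It has a single vertex.

**Proposition 5.1.** *If $X$ is a compact CS set and $G=\mathrm{Homeo}(X)$, then $\overline BG$ is acyclic.*

*Proof.* We identify the bar complex with the complex of tuples $(x_0,\dots,x_k)$ in $G$ modulo right translation, the entries being $x_{j-1}x_j^{-1}$. Sending a singular simplex to its tuple of vertices defines a chain map $\nu$ from the chains of $\overline BG$ to the bar complex.

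Fix $m\ge1$, and write $B(x,\rho)$ for the open ball in $G$. By local contractibility and right invariance, there are numbers $0<\rho_0<\dots<\rho_{m+1}$ such that $B(x,2\rho_j)$ contracts inside $B(x,\rho_{j+1})$ for all $x$ and all $j\le m$.

We construct an equivariant chain map $\Phi$, from tuples of diameter less than $\rho_0$ to singular chains of $G$, in degrees at most $m+1$. It will send $(x_0,\dots,x_k)$ to a chain in $B(x_0,\rho_k)$. In degree zero it is the identity. Inductively, $\Phi$ of the boundary of a $k$-tuple is a reduced cycle in $B(x_0,2\rho_{k-1})$, and so it bounds in $B(x_0,\rho_k)$. We choose a filling for one tuple in each orbit and translate, which is possible because the action is free.

In the same way we construct an equivariant operator $T$ on singular simplices $\tau$ of dimension $k\le m$ and diameter less than $\rho_0$. It vanishes in degree zero and satisfies
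$$\partial T\tau=\tau-\Phi\nu\tau-T\partial\tau.$$
If $x_0$ is the first vertex of $\tau$, the right side is inductively a cycle in $B(x_0,2\rho_k)$, and we choose $T\tau$ in $B(x_0,\rho_{k+1})$. Both $\Phi$ and $T$ descend to the quotients by $G^\delta$.

Let $z$ be an $m$-cycle of $\overline BG$. Barycentric subdivision commutes with translation, so we may assume that the simplices of $z$ are arbitrarily small. By Theorem 1.3, $\nu z=\partial w$ for a chain $w$ of tuples of diameter less than $\rho_0$. Then
$$z=\Phi\nu z+\partial Tz=\partial(\Phi w+Tz).$$
Thus $z$ is a boundary. ∎

### 5.3 Preserving subspaces

*Proof of Theorem 1.4.* We show that $G$ is a retract, as a topological group, of the full homeomorphism group of another compact CS set $X'$. Then $\overline BG$ is a retract of an acyclic space, by Proposition 5.1. The assertion about local coefficients follows from the Serre spectral sequence.

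Let $n$ be the top degree of the filtration of $X$. Let $Y_1,\dots,Y_p$ be a list in which each of $X,Z_1,\dots,Z_r$ appears twice. Put $n_l=l(n+1)$ and
$$F_l=Y_l\times S^{n_l}.$$
Form $X'$ by gluing each $F_l$ to $X$ along $Y_l\times\{*\}$. Stratify it by the strata of $X$ together with the products of the strata of $Y_l$ with $S^{n_l}\setminus\{*\}$.

We check that $X'$ is a CS set. In a conical chart $\mathbb R^k\times cL$ of $X$, each $Y_l$ is either empty or of the form $\mathbb R^k\times cL_l$, with $L_l\subset L$ closed. This is because $Y_l$ is a closed union of components of strata. In particular, $Y_l$ is a CS set, so the points of $X'\setminus X$ have conical neighbourhoods. Near a point of $X$, the space $X'$ is the product of $\mathbb R^k$ with
$$cL\ \cup\ \bigcup_l\big(cL_l\times\mathbb R^{n_l}\big),$$
the union being over those $l$ for which $Y_l$ meets the chart. This is again an open cone on a compact filtered space.

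At a point of $F_l$ which lies in no $F_{l'}$ with $l'>l$, the local covering dimension of $X'$ lies between $n_l$ and $n_l+n$. These ranges are disjoint. Hence every homeomorphism of $X'$ preserves each of the sets $E_l=\bigcup_{l'\ge l}F_{l'}$. It therefore preserves $F_l$, which is the closure of $E_l\setminus E_{l+1}$.

Each of $X,Z_1,\dots,Z_r$ is the intersection of two of the $F_l$, so it is preserved as well. Restriction to $X$ thus defines a continuous homomorphism $\mathrm{Homeo}(X')\to G$. It has a continuous section, which sends $g$ to the homeomorphism equal to $g\times\mathrm{id}$ on each $F_l$. ∎

## 6. Examples

### 6.1 Polyhedra and varieties

A finite simplicial complex, filtered by its skeleta, is a CS set. Its subcomplexes are closed unions of components of strata.

**Corollary 6.1.** *Let $X$ be a finite polyhedron. Let $G$ be its homeomorphism group, or the subgroup preserving finitely many given subpolyhedra. Then $BG^\delta\to BG$ has acyclic homotopy fibre.*

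This covers compact real and complex algebraic varieties with arbitrary singularities, and the underlying spaces of compact smooth orbifolds. It also covers pairs, such as a closed PL manifold together with a singular subpolyhedron.

**Corollary 6.2.** *Let $Y$ be a locally compact space whose one-point compactification is a CS set with $\infty$ in its $0$-stratum. Then $B\mathrm{Homeo}(Y)^\delta\to B\mathrm{Homeo}(Y)$ has acyclic homotopy fibre. In particular, this holds for every locally compact semialgebraic set, and so for every real or complex quasi-projective variety.*

*Proof.* Since $Y$ is locally compact and locally connected, $\mathrm{Homeo}(Y)$ is isomorphic as a topological group to the stabilizer of $\infty$ in the homeomorphism group of the compactification [A]. Apply Theorem 1.4 with $Z_1=\{\infty\}$.

The one-point compactification of a locally compact semialgebraic set is semialgebraic, and it can be triangulated with $\infty$ as a vertex [BCR, Chapters 2 and 9]. ∎

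**Remark 6.3.** For closed manifolds and interiors of compact manifolds, Theorem 1.4 and Corollary 6.2 recover the theorems of Thurston and McDuff.

### 6.2 Flat bundles and central extensions

**Corollary 6.4.** *Let $G$ be as in Theorem 1.4 or Corollary 6.2, and let $G_0$ be its identity path component.*

1. *Every bundle with structure group $G$ over a CW complex $B$ becomes flat after pullback along some map $B'\to B$ with acyclic homotopy fibres.*
2. *The discrete group $G_0^\delta$ is perfect, and $H_2(G_0^\delta)\cong\pi_1(G_0)$.*

*Proof.* For (1), let $B'$ be the homotopy pullback of $BG^\delta\to BG$ along the classifying map.

For (2), note that $\overline BG_0=\overline BG$. Hence $H_*(G_0^\delta)\cong H_*(BG_0)$. Since $BG_0$ is simply connected with $\pi_2(BG_0)=\pi_1(G_0)$, the Hurewicz theorem gives both assertions. ∎

### 6.3 Two computations

**Example 6.5.** Let $X$ consist of $k\ge3$ discs glued along their common boundary circle. Restriction to this circle maps $\mathrm{Homeo}_0(X)$ onto $\mathrm{Homeo}_+(S^1)$, with a continuous section given by coning. The kernel is contractible by the Alexander trick. Hence
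$$H^*\big(\mathrm{Homeo}_0(X)^\delta;\mathbb Z\big)\cong\mathbb Z[e],$$
where $e$ is the Euler class of the action on the singular circle.

**Example 6.6.** Let $L$ be any compact CS set. Let $G$ be the group of homeomorphisms of the closed cone on $L$ which preserve the apex and the base. By the Alexander trick, restriction $G\to\mathrm{Homeo}(L)$ is a homotopy equivalence of topological groups. Applying Theorem 1.4 to both groups shows that
$$H_*(G^\delta)\longrightarrow H_*\big(\mathrm{Homeo}(L)^\delta\big)$$
is an isomorphism.
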